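\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bet}{\boldsymbol{\eta}}

\begin{document}

\title{On prime points of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the prime solutions of $p_1^3+p_2^3+p_3^3=p_4^3+p_5^3+p_6^3$ approximate every positive real solution up to scaling. Hence the affine Fermat cubic in six variables has saturation number exactly $6$. We also prove that prime points are Zariski dense on a general cubic hypersurface in $n\geq6$ variables through two suitable planes which meet in a line. The proofs combine quadric fibrations, elliptic curves and the Green--Tao--Ziegler theorem.
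\end{abstract}

\maketitle

\section{Introduction}
This paper is about cubic equations in six prime variables.

We call $\bx\in\Z^n$ a \emph{prime point} if $|x_1|,\dots,|x_n|$ are all prime. Let $C$ be a non-singular rational cubic form in $n\geq 3$ variables. Its \emph{saturation number} $r(C)$ is the least $r$ such that the affine hypersurface $C=0$ has a Zariski dense set of integral points at which $x_1\cdots x_n$ is non-zero and has at most $r$ prime factors, counted with multiplicity. The points with a coordinate equal to $\pm1$ are not dense. Therefore $r(C)\geq n$, with equality exactly when the prime points are Zariski dense. Equality is expected when $n$ is not too small and there is no local obstruction.

Saturation numbers were introduced for group orbits by Bourgain, Gamburd and Sarnak \cite{BGS}, and Rydin Myerson \cite{RM} surveys the corresponding problem for varieties. Sofos and Wang \cite{SW} proved finite saturation for unirational projective varieties, and obtained the bound $42$ for the Fermat cubic threefold. Prime points are harder to find. The circle method produces them on general hypersurfaces in very many variables, by work of Cook and Magyar \cite{CM}, Liu and Zhao \cite{LZ} and Diao and Yamagishi \cite{DY}. For diagonal cubic equations the method of Hua \cite{Hua} needs nine variables, and sums of eight cubes of primes are the subject of the recent preprint \cite{Eight}. None of these results gives prime points in six variables.

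Our main object is the Fermat cubic fourfold, defined in $\PP^5$ by the form
\begin{equation*}
F(\bx)=x_1^3+x_2^3+x_3^3+x_4^3+x_5^3+x_6^3.
\end{equation*}
Its prime points with three positive coordinates correspond to the solutions of
\begin{equation}\label{eq:33}
p_1^3+p_2^3+p_3^3=p_4^3+p_5^3+p_6^3.
\end{equation}
The trivial solutions, in which the two sides involve the same primes, lie on finitely many planes. Wang and Zhang \cite{WZ} recently proved that an integer can have arbitrarily many representations as a sum of three cubes of primes, as Erd\H{o}s had asserted. In particular \eqref{eq:33} has infinitely many non-trivial solutions. We show that there are solutions in every real direction.

Let $\mathcal{C}$ be the set of real zeros $\bxi$ of $F$, with $\xi_1\cdots\xi_6\neq0$, which satisfy one of the following conditions.
\begin{enumerate}
\item[(a)] Exactly three coordinates are positive.
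\item[(b)] Exactly four coordinates have the same sign, and $\min_i|\xi_i|$ is attained at one of these four.
\end{enumerate}
Case (a) covers every positive real solution of \eqref{eq:33}. Case (b) concerns sums of four cubes of primes which are also sums of two.

\begin{thm}\label{thm:1}
Let $\bxi\in\mathcal{C}$ and $\varepsilon>0$. Put
\begin{equation*}
N(\bxi,\varepsilon,B)=\#\Big\{\text{prime points }\bx\in\Z^6:\ F(\bx)=0,\ \Big|\frac{\bx}{B}-\bxi\Big|<\varepsilon\Big\}.
\end{equation*}
If $B$ is large enough in terms of $\bxi$ and $\varepsilon$, then
\begin{equation*}
N(\bxi,\varepsilon,B)\gg_{\bxi,\varepsilon}B^2(\log B)^{-6}.
\end{equation*}
Consequently the prime solutions of \eqref{eq:33} are Zariski dense, and $r(F)=6$.
\end{thm}

The method does not depend on the form being diagonal. A cubic form in $n$ variables which vanishes on two planes meeting in a line can be written as
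\begin{equation}\label{eq:C}
C=L_1L_2L_3+M_1A_1+\dots+M_{n-4}A_{n-4},
\end{equation}
with linear forms $L_i$, $M_j$ and quadratic forms $A_j$. We write $\Pi_i$ for the subspace $L_i=M_1=\dots=M_{n-4}=0$.

\begin{thm}\label{thm:2}
Let $n\geq6$, and let $L_1,L_2,L_3,M_1,\dots,M_{n-4}$ be linearly independent rational linear forms in $x_1,\dots,x_n$. Assume that $\Pi_1$ has a real point with positive coordinates, and a point with coordinates in $\Z_p^\times$ for every prime $p$. Assume also that no $x_i$ vanishes identically on $\Pi_3$. Then there is a non-empty Zariski open set of tuples of quadratic forms $(A_1,\dots,A_{n-4})$ with the following property. For each rational tuple in this set, the form \eqref{eq:C} is non-singular and its zeros in positive primes are Zariski dense in the affine hypersurface $C=0$. In particular $r(C)=n$.
\end{thm}

The hypothesis on $\Pi_1$ holds, for example, whenever $\Pi_1$ contains $(1,\dots,1)$.

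All of our prime points lie on rational lines. The use of lines in this context is due to Br\"udern, Dietmann, Liu and Wooley \cite{BDLW}. They deduced from the Green--Tao theorem that a rational line carries infinitely many points $(c_1p_1,\dots,c_np_n)$, where the integers $c_i$ depend on the line. This was applied to cubic forms in at least $31$ variables by Brandes and Dietmann \cite{BD} and Bernert and Hochfilzer \cite{BH}. Wang and Zhang \cite{WZ} applied the Green--Tao--Ziegler theorem to one explicit line, and so found equal sums of four fourth powers of primes.

For our theorems we need lines whose union is dense and for which every $c_i$ is $\pm1$. Such a line must not fall into a coordinate hyperplane modulo any prime. This is an integrality condition on the variety of lines. For a cubic fourfold that variety has trivial canonical class, and even the density of its rational points is a delicate matter; see Amerik and Voisin \cite{AV}.

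We proceed as follows. Projection from a plane presents the hypersurface as a family of quadric surfaces, as in the work of Voisin \cite{V} and Hassett \cite{Has}. A fibre with a rational point is ruled over $\Q$ when its determinant is a square. The latter condition defines a double cover of the base, which for a fourfold is birational to a K3 surface. On this cover we find elliptic curves along which the local conditions for primes hold automatically at all large $p$. The origin of each curve corresponds to a pair of rational planes, where the local conditions hold at every $p$. Suitable multiples of a point of infinite order therefore satisfy all the conditions at once. We obtain points of infinite order from a ramification argument of Bogomolov and Tschinkel \cite{BT}.

Some questions remain open. One expects $N(\bxi,\varepsilon,B)$ to have order $B^3(\log B)^{-6}$ away from the trivial planes, which is larger than our lower bound. We prove nothing about $p_1^3+\dots+p_5^3=p_6^3$, since by strict convexity no real line of the fourfold passes through such a point. Finally, suppose that the saturation number is defined by density in $\PP^5$, as in \cite{SW}. Then one coordinate may equal $\pm1$ on a dense set, though two may not. Theorem \ref{thm:1} shows that this number is $5$ or $6$, and we do not decide which.

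As regards notation, $p$ always denotes a prime and $|\cdot|$ is the maximum norm. The determinant of a quadratic form is that of its symmetric matrix. A \emph{unit point} over $\Q_p$ is a vector whose coordinates $x_1,\dots,x_n$ all lie in $\Z_p^\times$.

\section{The Fermat cubic fourfold}
\subsection{Preliminary steps}
The lemmas in this subsection and the next are used for both theorems. The first is a case of the main theorem of Green and Tao \cite{GT}, which is unconditional by Green and Tao \cite{GT2} and Green, Tao and Ziegler \cite{GTZ}.

\begin{lem}\label{lem:gtz}
Let $\psi_1,\dots,\psi_n\in\Z[s,t]$ be pairwise non-proportional linear forms. Suppose that for every $p$ there is $(s,t)\in\Z^2$ with $p\nmid\psi_1(s,t)\cdots\psi_n(s,t)$. Let $K\subset\R^2$ be a non-empty bounded open convex set on which all the $\psi_i$ are positive. Then, for large $B$,
\begin{equation*}
\#\{(s,t)\in\Z^2\cap BK:\ \psi_1(s,t),\dots,\psi_n(s,t)\text{ are prime}\}\gg B^2(\log B)^{-n}.
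\end{equation*}
\end{lem}

For $\Omega\subset\Z^n$, let $\mathcal{L}(\Omega)$ be the set of limits of convergent sequences $\bx_j/B_j$ with $\bx_j\in\Omega$ and $B_j\to\infty$. The next lemma turns real approximation into Zariski density.

\begin{lem}\label{lem:dense}
Let $\Omega$ be a non-empty set of integral zeros of a form $C$. If $C$ divides every form which vanishes on $\mathcal{L}(\Omega)$, then $C$ divides every polynomial which vanishes on $\Omega$.
\end{lem}
\begin{proof}
Let $R$ be a counterexample of least degree $d$, and let $R_d$ be its homogeneous part of degree $d$. If $\bx_j/B_j\to\bet$ as above, then $R_d(\bet)=\lim B_j^{-d}R(\bx_j)=0$. Hence $C$ divides $R_d$, and $R-R_d$ is a counterexample of smaller degree.
\end{proof}

We also need two facts about elliptic curves. The first is the argument from \cite{BT} mentioned above.

\begin{lem}\label{lem:spec}
Let $U$ be a geometrically irreducible variety over $\Q$, and let $\mathcal{E}\to U$ be a smooth family of elliptic curves with zero section $O$. Let $P\neq O$ be a section which agrees with $O$ at some point of $U(\overline{\Q})$. Then $P(h)$ has infinite order for all $h\in U(\Q)$ outside a proper closed subset of $U$.
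\end{lem}
\begin{proof}
Put $N=12!$. In characteristic zero $\mathcal{E}[N]$ is finite and \'etale over $U$. Since $U$ is connected, two sections of $\mathcal{E}[N]$ which agree at one geometric point are equal. Thus $P$ is not a section of $\mathcal{E}[N]$, and the equation $NP(h)=O(h)$ defines a proper closed subset. By Mazur's theorem \cite{Maz}, a rational torsion point of an elliptic curve over $\Q$ has order at most $12$. So this subset contains every rational $h$ for which $P(h)$ is torsion.
\end{proof}

\begin{lem}\label{lem:rec}
Let $E$ be an elliptic curve over $\Q$ of positive rank, and let $S$ be a finite set of primes. For $p\in S$ let $\mathcal{N}_p$ be a neighbourhood of the origin in $E(\Q_p)$. Then every non-empty open subset of the identity component $E(\R)^0$ contains infinitely many rational points which lie in $\mathcal{N}_p$ for all $p\in S$.
\end{lem}
\begin{proof}
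The group $E(\Q_p)$ is profinite, so $\mathcal{N}_p$ contains a subgroup of finite index. Let $N$ be a positive even integer divisible by all these indices, and let $P\in E(\Q)$ have infinite order. The multiples of $NP$ lie in every $\mathcal{N}_p$. They form an infinite subgroup of the circle group $E(\R)^0$, and such a subgroup is dense.
\end{proof}

\subsection{Prime points on quadric surfaces}
Let $V\subset\Q^n$ be a subspace of dimension four, and let $Q$ be a quadratic form on $V$. Fix a basis of $V$. Let $G$ be the matrix of $Q$, and let $\mathbf{v}_i$ be the coefficient vector of the linear form $x_i|_V$. We say that $Q$ is \emph{transverse} if $\det G\neq0$, if the $\mathbf{v}_i$ are pairwise non-proportional, and if
\begin{equation}\label{eq:dual}
\mathbf{v}_i^{T}G^{-1}\mathbf{v}_i\neq0\qquad(1\leq i\leq n).
\end{equation}
These conditions do not depend on the basis. The last says that no coordinate hyperplane is tangent to the quadric.

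\begin{lem}\label{lem:quad}
Suppose that $Q$ is transverse, that its determinant is a rational square, and that it vanishes at a unit point of $V\otimes\Q_p$ for every $p$. Let $\bet\in V\otimes\R$ be a zero of $Q$ with $\eta_1\cdots\eta_n\neq0$, and let $\varepsilon>0$. Then, for large $B$,
\begin{equation*}
\#\Big\{\text{prime points }\bx\in V:\ Q(\bx)=0,\ \Big|\frac{\bx}{B}-\bet\Big|<\varepsilon\Big\}\gg B^2(\log B)^{-n}.
\end{equation*}
\end{lem}
\begin{proof}
We may assume that $\varepsilon<\min_i|\eta_i|$. By the Hasse--Minkowski theorem $Q$ is isotropic over $\Q$, so it splits off a hyperbolic plane. The orthogonal complement has determinant $-1$ modulo squares, and is therefore hyperbolic too. Thus we can identify $V$ with the space $\Q^2\otimes\Q^2$ of $2\times2$ matrices in such a way that $Q$ is the determinant. Over any extension of $\Q$, the zeros of $Q$ are then the tensors $\sigma\otimes\tau$. We have
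\begin{equation*}
x_i(\sigma\otimes\tau)=\sigma^{T}N_i\tau
\end{equation*}
for certain rational $2\times2$ matrices $N_i$. In these coordinates the left side of \eqref{eq:dual} equals $4\det N_i$. Hence the $N_i$ are invertible and pairwise non-proportional.

Each $[\tau]\in\PP^1$ gives a two-dimensional subspace $W_\tau=\{\sigma\otimes\tau\}$ on which $Q$ vanishes. Let $S$ consist of the primes $p\leq n$ and the primes for which some $N_i$ is not in $\mathrm{GL}_2(\Z_p)$. We impose the following conditions on $[\tau]$.
\begin{enumerate}
\item[(i)] For each $p\in S$, the space $W_\tau$ has a unit point over $\Q_p$.
\item[(ii)] The space $W_\tau$ has a real point $\bx$ with $|\bx-\bet|<\varepsilon$.
\item[(iii)] The vectors $N_1\tau,\dots,N_n\tau$ are pairwise non-proportional.
\end{enumerate}
By our hypotheses, (i) defines a non-empty open subset of $\PP^1(\Q_p)$ for each $p\in S$, and (ii) defines one of $\PP^1(\R)$. Condition (iii) fails only at eigenvectors of the non-scalar matrices $N_i^{-1}N_j$ with $i\neq j$, so it excludes finitely many points. By weak approximation there is a primitive $\tau\in\Z^2$ satisfying all three conditions.

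Now let $p\notin S$. Each $N_i\tau$ lies in $\Z_p^2$ and is non-zero modulo $p$. So each of the $n$ forms $\sigma\mapsto\sigma^TN_i\tau$ vanishes at just one of the $p+1>n$ points of $\PP^1(\F_p)$. It follows that $W_\tau$ has a unit point over $\Q_p$ for every prime $p$.

Let $\mathbf{e}_1,\mathbf{e}_2$ be a basis of the lattice $W_\tau\cap\Z^n$. This is also a $\Z_p$-basis of $(W_\tau\otimes\Q_p)\cap\Z_p^n$ for each $p$. Therefore the integral linear forms
\begin{equation*}
\psi_i(s,t)=\operatorname{sgn}(\eta_i)\,x_i(s\mathbf{e}_1+t\mathbf{e}_2)
\end{equation*}
satisfy the congruence hypothesis of Lemma \ref{lem:gtz}. They are pairwise non-proportional by (iii). The set
\begin{equation*}
K=\{(s,t)\in\R^2:\ |s\mathbf{e}_1+t\mathbf{e}_2-\bet|<\varepsilon\}
\end{equation*}
is bounded, open and convex, and it is non-empty by (ii). The $\psi_i$ are positive on $K$, so Lemma \ref{lem:gtz} gives the result.
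\end{proof}

\subsection{The Hesse pencil}
We now turn to the form $F$. For a non-zero vector $\bu=(u_1,u_2,u_3)$, let $V_{\bu}$ be the four-dimensional space parametrised by
\begin{equation}\label{eq:param}
x_{2i-1}=u_it+m_i,\qquad x_{2i}=u_it-m_i\qquad(i=1,2,3).
\end{equation}
Write $T(\bu)=u_1^3+u_2^3+u_3^3$. On $V_{\bu}$ we have $F=2tQ_{\bu}$, where
\begin{equation}\label{eq:Qu}
Q_{\bu}(\bmm,t)=3(u_1m_1^2+u_2m_2^2+u_3m_3^2)+T(\bu)t^2.
\end{equation}
The determinant of $Q_{\bu}$ is $27u_1u_2u_3T(\bu)$. For the linear forms $u_it\pm m_i$, the left side of \eqref{eq:dual} is $1/(3u_i)+u_i^2/T(\bu)$. Hence $Q_{\bu}$ is transverse provided that
\begin{equation}\label{eq:trans}
u_1u_2u_3T(\bu)\prod_{i=1}^3\big(T(\bu)+3u_i^3\big)\neq0.
\end{equation}

To make the determinant a square, we take $\bu$ on one of the plane cubics
\begin{equation*}
E_\mu:\quad u_1^3+u_2^3+u_3^3=3\mu^2u_1u_2u_3.
\end{equation*}
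The determinant is then $(9\mu u_1u_2u_3)^2$. The curve $E_\mu$ belongs to the Hesse pencil. It is non-singular when $\mu^6\neq1$, and its flexes are then its nine points with $u_1u_2u_3=0$. We take the flex $O=(0:1:-1)$ as origin.

\begin{lem}\label{lem:rank}
Every non-empty open interval in $(0,\infty)$ contains a rational number $\mu\neq1$ for which $E_\mu$ has positive rank over $\Q$.
\end{lem}
\begin{proof}
Put $g(h)=11h^2+1$, and define
\begin{align*}
\bu(h)&=\big(8h(h^2-1),\ (h+1)g(h),\ (h-1)g(h)\big),\\
\mu(h)&=\frac{23h^4+26h^2-1}{2(1-h^2)g(h)}.
\end{align*}
The product of the coordinates of $\bu(h)$ is $8h(h^2-1)^2g(h)^2$. Moreover
\begin{align*}
T(\bu(h))&=2h\big(256h^2(h^2-1)^3+(h^2+3)g(h)^3\big)\\
&=2h\big(1587h^8+3588h^6+1890h^4-156h^2+3\big)\\
&=6h(23h^4+26h^2-1)^2.
\end{align*}
Thus $P(h)=[\bu(h)]$ is a point of $E_{\mu(h)}$.

Let $U\subset\A^1$ be the open set on which $(1-h^2)g(h)\neq0$ and $\mu(h)^6\neq1$. Since $\mu(0)=-\frac12$, we have $0\in U$. The section $P$ is not identically $O$, but $P(0)=O$. By Lemma \ref{lem:spec}, the point $P(h)$ has infinite order for all but finitely many rational $h$.

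The function $\mu(h)$ is continuous on $[0,1)$, is negative at $0$, and tends to $+\infty$ as $h\to1$. The preimage of the given interval therefore contains an open interval, and the lemma follows.
\end{proof}

Let $\mathcal{G}$ be the set of $[\bu]\in\PP^2(\Q)$ such that $\det Q_{\bu}$ is a square and the equation
\begin{equation}\label{eq:conic}
u_1m_1^2+u_2m_2^2+u_3m_3^2=0
\end{equation}
has a solution $\bmm\in(\Z_p^\times)^3$ for every $p$. Taking $t=0$ in \eqref{eq:param} and \eqref{eq:Qu}, we see that such a solution gives a unit point at which $Q_{\bu}$ vanishes. Let $\mathcal{U}\subset\PP^2(\R)$ be the open set on which $u_1u_2u_3T(\bu)>0$ and the $u_i$ do not all have the same sign.

\begin{lem}\label{lem:good}
The set $\mathcal{G}\cap\mathcal{U}$ is dense in $\mathcal{U}$.
\end{lem}
\begin{proof}
Let $\mathcal{N}\subset\mathcal{U}$ be non-empty, open and connected. The function $T(\bu)/(3u_1u_2u_3)$ is positive and non-constant on $\mathcal{N}$, so its image contains an open interval. By Lemma \ref{lem:rank} there is a positive rational $\mu\neq1$ such that $E=E_\mu$ has positive rank and $E(\R)$ meets $\mathcal{N}$.

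We first check that $E(\R)\cap\mathcal{N}$ lies in the identity component. The only real points of $E$ on the coordinate lines are $O$ and its two images under cyclic permutation of the coordinates. These flexes have order dividing $3$, so they lie in $E(\R)^0$. The cyclic permutation therefore preserves $E(\R)^0$, and also the other component if there is one. That component avoids the coordinate lines, so it lies in one of the four triangles into which they divide $\PP^2(\R)$. The only triangle preserved by the cyclic permutation is the one in which the $u_i$ have the same sign, and this is disjoint from $\mathcal{N}$.

Let $S$ consist of $2$, $3$, $5$ and the primes dividing the denominator of $\mu$. We claim that \eqref{eq:conic} is soluble in $p$-adic units whenever $p\notin S$ and $[\bu]\in E(\Q)$. Take $\bu\in\Z^3$ primitive. By the equation of $E$, the prime $p$ divides at most one $u_i$.

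If $p\nmid u_1u_2u_3$, then \eqref{eq:conic} is a smooth conic over $\F_p$. It has $p+1\geq8$ points, of which at most six lie on the coordinate lines. If instead $p\mid u_3$, say, then the equation of $E$ shows that $\rho=-u_1/u_2$ satisfies $\rho^3=1$ in $\F_p$. Hence $\bmm=(1,\rho^2,1)$ solves \eqref{eq:conic} modulo $p$. In both cases we have a non-singular solution modulo $p$ with $m_1m_2m_3\neq0$, and the claim follows from Hensel's lemma.

Now let $p\in S$. The function $-(u_1+u_3)/u_2$ takes the value $1$ at $O$. It is therefore the square of a unit on some neighbourhood $\mathcal{N}_p$ of $O$ in $E(\Q_p)$. For $[\bu]\in\mathcal{N}_p$ we can thus solve \eqref{eq:conic} with $m_1=m_3=1$ and $m_2\in\Z_p^\times$.

By Lemma \ref{lem:rec}, the set $E(\R)^0\cap\mathcal{N}$ contains a rational point which lies in $\mathcal{N}_p$ for every $p\in S$. This point belongs to $\mathcal{G}$.
\end{proof}

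\subsection{The proof of Theorem 1}
We are free to permute the coordinates of $\bxi$ and to replace $\bxi$ by $-\bxi$. After reducing $\varepsilon$, we may also replace $\bxi$ by a nearby real zero of $F$. We use this freedom to arrange that
\begin{equation*}
\bu^*=\tfrac12(\xi_1+\xi_2,\ \xi_3+\xi_4,\ \xi_5+\xi_6)
\end{equation*}
defines a point of $\mathcal{U}$.

In case (a), let the coordinates be $a_1,a_2,a_3,-b_1,-b_2,-b_3$, with $a_i,b_i>0$. We may assume that $a_1+a_2+a_3<b_1+b_2+b_3$. Since the two sums of cubes are equal, some $a_i$ then exceeds some $b_j$, say $a_3>b_3$. Order the coordinates so that
\begin{equation*}
2\bu^*=(a_1+a_2,\ a_3-b_3,\ -b_1-b_2).
\end{equation*}
We have $u_1^*,u_2^*>0$ and $-u_3^*>u_1^*+u_2^*$. Hence $u_1^*u_2^*u_3^*$ and $T(\bu^*)$ are both negative, and $[\bu^*]\in\mathcal{U}$.

In case (b), let the coordinates be $a_1,\dots,a_4,-b_1,-b_2$, with $a_1\geq\dots\geq a_4>0$ and $b_1\geq b_2\geq a_4$. By slightly decreasing $a_4$ and increasing $a_1$, we may assume that $a_4<b_2$. We also have $a_3<b_1$, because $3a_3^3<b_1^3+b_2^3\leq2b_1^3$. Order the coordinates so that
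\begin{equation*}
2\bu^*=(a_1+a_2,\ a_3-b_1,\ a_4-b_2).
\end{equation*}
Then $u_1^*>0$ and $u_2^*,u_3^*<0$. Furthermore
\begin{align*}
(a_1+a_2)^3>a_1^3+a_2^3&=(b_1^3-a_3^3)+(b_2^3-a_4^3)\\
&>(b_1-a_3)^3+(b_2-a_4)^3.
\end{align*}
So $T(\bu^*)>0$, and again $[\bu^*]\in\mathcal{U}$.

In both cases $\bxi$ is given by \eqref{eq:param} with $\bu=\bu^*$, $t=1$ and some $\bmm=\bmm^*$, and we have $Q_{\bu^*}(\bmm^*,1)=0$. For $\bu$ near $\bu^*$ put
\begin{equation*}
\lambda(\bu)=\Big(\frac{-T(\bu)}{3\sum_{i}u_i(m_i^*)^2}\Big)^{1/2}.
\end{equation*}
Since $T(\bu^*)\neq0$, this is a continuous real function with $\lambda(\bu^*)=1$. It satisfies $Q_{\bu}(\lambda(\bu)\bmm^*,1)=0$.

By Lemma \ref{lem:good} there are rational vectors $\bu$ arbitrarily close to $\bu^*$ which satisfy \eqref{eq:trans} and have $[\bu]\in\mathcal{G}$. Fix one so close that the point $\bet\in V_{\bu}\otimes\R$ with parameters $(\lambda(\bu)\bmm^*,1)$ has non-zero coordinates and satisfies $|\bet-\bxi|<\varepsilon/2$. The form $Q_{\bu}$ meets all the hypotheses of Lemma \ref{lem:quad}, and its zeros are zeros of $F$. Applying that lemma with $\varepsilon/2$ in place of $\varepsilon$, we obtain
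\begin{equation*}
N(\bxi,\varepsilon,B)\gg B^2(\log B)^{-6}.
\end{equation*}

Finally, let $\Omega$ be the set of vectors $(p_1,p_2,p_3,-p_4,-p_5,-p_6)$ arising from \eqref{eq:33}. We have shown that $\mathcal{L}(\Omega)$ contains every real zero of $F$ with this pattern of signs. These zeros form a non-empty open set of smooth real points on the irreducible hypersurface $F=0$, so they are Zariski dense in it. By Lemma \ref{lem:dense} the set $\Omega$ is Zariski dense as well. Hence $r(F)=6$. \qed

\section{Cubic hypersurfaces containing two planes}
\subsection{The quadric fibration}
We keep the notation and hypotheses of Theorem \ref{thm:2}, and put $k=n-4\geq2$. We use the rational coordinates
\begin{equation*}
a_j=M_j\quad(1\leq j\leq k),\qquad z=L_3,\qquad m_1=L_1,\qquad m_2=L_2,
\end{equation*}
together with one further linear form $m_3$. The terms prime point, unit point and transverse still refer to the original coordinates $x_i$.

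For a non-zero vector $\bu=(\ba,z)$, let $V_{\bu}$ be the four-dimensional space of vectors $(t\ba,tz,\bmm)$. It contains $\Pi_3$ as the subspace $t=0$. On $V_{\bu}$ we have $C=tQ_{\bu}$, where now
\begin{equation}\label{eq:Q2}
Q_{\bu}(\bmm,t)=zm_1m_2+\sum_{j=1}^ka_jA_j(t\ba,tz,\bmm).
\end{equation}
We have $Q_{\lambda\bu}(\bmm,t)=\lambda Q_{\bu}(\bmm,\lambda t)$ for $\lambda\neq0$. So rescaling $\bu$ changes neither $V_{\bu}$ nor the set of zeros of $Q_{\bu}$ in it.

Write $\Delta(\ba,z)=\det Q_{\bu}$, and define linear forms $\alpha,\beta,\gamma$ in $\ba$ by
\begin{equation*}
\sum_{j=1}^ka_jA_j(\mathbf{0},z,0,0,m_3)=\alpha(\ba)m_3^2+2\beta(\ba)m_3z+\gamma(\ba)z^2.
\end{equation*}
Fix $\ba$ and let $z\to\infty$. Every coefficient of $Q_{\bu}(\bmm,t/z)$ remains bounded, except for that of $m_1m_2$, which is $z+O(1)$. The part involving only $m_3$ and $t$ tends to $\alpha m_3^2+2\beta m_3t+\gamma t^2$. It follows that $\Delta$ has degree at most $4$ in $z$, and that the coefficient of $z^4$ is
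\begin{equation*}
\delta(\ba)=\tfrac14\big(\beta(\ba)^2-\alpha(\ba)\gamma(\ba)\big).
\end{equation*}
Let $D(\ba)$ be the discriminant of the binary quartic form
\begin{equation*}
f_{\ba}(z,y)=y^4\Delta(\ba,z/y).
\end{equation*}

We shall twice use the following remark. Among pairs of polynomials $(R_1,R_2)$ of bounded degree with $R_1\neq0$, the condition $R_1\mid R_2$ is Zariski closed. Indeed, multiplication by $R_1$ is an injective linear map, so membership of its image is expressed by the vanishing of minors.

\begin{lem}\label{lem:gen}
There is a non-empty Zariski open set of tuples $(A_1,\dots,A_k)$ for which the following statements hold.
\begin{enumerate}
\item[(i)] The form $C$ is non-singular.
\item[(ii)] The forms $\alpha$ and $\beta$ are linearly independent.
\item[(iii)] The form $\delta$ has rank at least $2$, and there is $\ba_0\in\overline{\Q}^k$ with $\delta(\ba_0)=0$ and $D(\ba_0)\neq0$.
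\item[(iv)] The Zariski open set $\mathcal{T}\subset\A^{k+1}$ of vectors $\bu$ for which $Q_{\bu}$ is transverse is non-empty.
\end{enumerate}
\end{lem}
\begin{proof}
The tuples form an affine space, so we may treat the four statements separately.

(i) Consider the linear system spanned by $L_1L_2L_3$ and the cubic forms divisible by some $M_j$. Its base locus in $\PP^{n-1}$ is $\Pi_1\cup\Pi_2\cup\Pi_3$, and by Bertini's theorem its general member is smooth elsewhere. At a point of the base locus we have
\begin{equation*}
dC=d(L_1L_2L_3)+\sum_jA_j\,dM_j.
\end{equation*}
This vanishes only if the point lies on one of the three lines in which two of the planes meet, and is a zero of every $A_j$. Since $k\geq2$, general forms $A_j$ have no common zero on these lines.

(ii) This condition is open. It can be satisfied because $\alpha$ and $\beta$ can be prescribed arbitrarily.

(iii) A quadratic form of rank at least $2$ is squarefree. So (iii) says that $\delta$ has rank at least $2$ and does not divide $D$, which is an open condition. For an example take
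\begin{equation*}
A_1=m_1^2+m_2^2+m_3^2+a_1z,\qquad A_2=z^2,\qquad A_j=0\quad(j>2).
\end{equation*}
Then $\delta=-a_1a_2/4$. At $\ba_0=(1,0,\dots,0)$ the form \eqref{eq:Q2} is
\begin{equation*}
m_1^2+zm_1m_2+m_2^2+m_3^2+zt^2.
\end{equation*}
Hence $f_{\ba_0}=zy(y^2-z^2/4)$, which has no repeated factor.

(iv) Let $i\neq j$, and recall that neither $x_i$ nor $x_j$ vanishes identically on $\Pi_3$. If they are not proportional on $\Pi_3$, they are not proportional on any $V_{\bu}$. Otherwise there is a unique $c$ such that $x_i-cx_j$ vanishes on $\Pi_3$. This difference is a non-zero linear form in $(\ba,z)$, and $x_i$, $x_j$ are proportional on $V_{\bu}$ only when it vanishes at $\bu$.

We can therefore fix a rational $\bu$, with $\ba\neq\mathbf{0}$, such that the $x_i$ are pairwise non-proportional on $V_{\bu}$. As the $A_j$ vary, \eqref{eq:Q2} runs through all quadratic forms on $V_{\bu}$. A general such form is non-degenerate and satisfies \eqref{eq:dual}.
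\end{proof}

From now on $(A_1,\dots,A_k)$ is a fixed rational tuple in this open set. When $D(\ba)\neq0$, the equation
\begin{equation*}
E_{\ba}:\quad w^2=f_{\ba}(z,y)
\end{equation*}
defines a smooth curve of genus one in the weighted projective plane in which $z,y,w$ have weights $1,1,2$. If $\delta(\ba)=c^2$, then $E_{\ba}$ contains the points $P_\pm=(1:0:\pm c)$, and we take $P_+$ as origin.

\begin{lem}\label{lem:rank2}
There is a Zariski dense set of $\ba\in\Q^k$ such that $D(\ba)\neq0$, the number $\delta(\ba)$ is a rational square, and $E_{\ba}$ has positive rank.
\end{lem}
\begin{proof}
By Lemma \ref{lem:gen}(iii), the quadratic form $c^2-\delta(\ba)$ in $(\ba,c)$ has rank at least $3$. So it defines a geometrically irreducible cone. By (ii) there is a rational $\ba$ with $\alpha(\ba)=0$ and $\beta(\ba)\neq0$, and then $(\ba,\beta(\ba)/2)$ is a smooth rational point of the cone. Hence the rational points of the cone are Zariski dense.

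Let $U$ be the open subset of the cone on which $D(\ba)\neq0$. The curves $E_{\ba}$ form a smooth family over $U$, with distinct sections $P_+$ and $P_-$. These sections agree at the point $(\ba_0,0)$ of $U(\overline{\Q})$. By Lemma \ref{lem:spec}, the point $P_-$ has infinite order for a Zariski dense set of $(\ba,c)\in U(\Q)$. The projection $U\to\A^k$ is dominant, and the lemma follows.
\end{proof}

\subsection{Local solubility}
Our next lemma shows that, once $\ba$ is fixed, the local conditions need attention at only finitely many places.

\begin{lem}\label{lem:local}
Let $\ba\in\Q^k$ satisfy $D(\ba)\neq0$. There are a finite set of primes $S$ and a number $Z>0$ with the following property. Let $z\in\Q$ satisfy $|z|>Z$, and $|z|_p>Z$ for all $p\in S$. Then the form $Q_{\bu}$ with $\bu=(\ba,z)$ vanishes at a unit point of $V_{\bu}\otimes\Q_p$ for every $p$, and at a point of $V_{\bu}\otimes\R$ with all $x_i$ positive.
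\end{lem}
\begin{proof}
Choose $S$ so large that every $p\notin S$ has the following properties. The prime $p$ is odd and large in terms of $n$. The change of coordinates from $\bx$ to $(\ba,z,\bmm)$ lies in $\mathrm{GL}_n(\Z_p)$. The given vector $\ba$ and the forms $A_j$ are $p$-integral, and $D(\ba)\in\Z_p^\times$. Finally, no $x_i$ vanishes identically on the reduction of $\Pi_1$ or of $\Pi_3$ modulo $p$.

Suppose first that $p\notin S$ and $z\in\Z_p$. The reduction of $Q_{\bu}$ modulo $p$ has rank at least $3$. For otherwise all its $3\times3$ minors would vanish, so $\Delta$ and $\partial\Delta/\partial z$ would both vanish modulo $p$ at $(\ba,z)$, contrary to $D(\ba)\in\Z_p^\times$. The reduced form therefore has $p^3+O(p^2)$ zeros in $\F_p^4$, of which at most $p$ are singular. It is irreducible, so it has at most $2p^2$ zeros on any hyperplane. Each $x_i$ is a non-zero linear form in $(\bmm,t)$ modulo $p$, as one sees by setting $t=0$. Hence there is a non-singular zero at which no $x_i$ vanishes. By Hensel's lemma it lifts to a unit point at which $Q_{\bu}$ vanishes.

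In the remaining cases we replace $\bu$ by $\bu'=(\ba/z,1)$. The parameters $(\bmm,t)$ now describe the vector $(t\ba/z,t,\bmm)$, and
\begin{equation}\label{eq:limit}
Q_{\bu'}(\bmm,t)=m_1m_2+z^{-1}\sum_{j=1}^ka_jA_j(t\ba/z,t,\bmm).
\end{equation}
When $z^{-1}$ is set equal to $0$, the parameters with $m_1=0$ describe exactly the points of $\Pi_1$. Those with $m_2\neq0$ are non-singular zeros of $m_1m_2$.

Suppose that $p\notin S$ and $z\notin\Z_p$, so that $z^{-1}\equiv0\pmod p$. Since $p$ is large, the reduction of $\Pi_1$ has a point at which $m_2x_1\cdots x_n\neq0$. This is a non-singular zero of \eqref{eq:limit} modulo $p$, and Hensel's lemma applies again.

Now let $p\in S$. By hypothesis $\Pi_1$ has a unit point over $\Q_p$, and after a small perturbation within $\Pi_1$ we may assume that $m_2\neq0$ there. Apply the implicit function theorem to \eqref{eq:limit} in the variable $m_1$. As $|z|_p\to\infty$, we obtain zeros in $V_{\bu}\otimes\Q_p$ which converge to the given point. They are unit points once $|z|_p$ is large. The same argument over $\R$, starting from a point of $\Pi_1$ with positive coordinates, completes the proof.
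\end{proof}

\subsection{The proof of Theorem 2}
Let $\Omega$ be the set of zeros of $C$ in positive primes. Take $\ba$ as in Lemma \ref{lem:rank2}, subject to the further condition that the line $\{\ba\}\times\A^1$ meets $\mathcal{T}$. By Lemma \ref{lem:gen}(iv), such vectors $\ba$ are still Zariski dense. Let $S$ and $Z$ be given by Lemma \ref{lem:local}.

The function $z/y$ on $E_{\ba}$ has a pole at the origin $P_+$. By Lemma \ref{lem:rec}, the curve therefore has infinitely many rational points $(z:1:w)$ with $|z|>Z$ and with $|z|_p>Z$ for all $p\in S$. For all but finitely many of them, $\bu=(\ba,z)$ lies in $\mathcal{T}$. Letting $\ba$ vary, we obtain a Zariski dense set $\mathcal{G}'\subset\Q^{k+1}$ of such vectors $\bu$.

Let $\bu\in\mathcal{G}'$. The form $Q_{\bu}$ is transverse and its determinant is $w^2$. By Lemma \ref{lem:local} it vanishes at a unit point over every $\Q_p$, and at some real point with all $x_i$ positive. Lemma \ref{lem:quad} now shows that $\Omega$ is non-empty, and that $\mathcal{L}(\Omega)$ contains every real zero of $Q_{\bu}$ with all $x_i$ positive. These zeros form a non-empty open set of smooth real points of the irreducible cone $Q_{\bu}=0$, so they are Zariski dense in that cone.

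Suppose that a form $R$ vanishes on $\mathcal{L}(\Omega)$. Then $Q_{\bu}(\bmm,t)$ divides $R(t\bu,\bmm)$ for every $\bu\in\mathcal{G}'$. Since $\mathcal{G}'$ is Zariski dense, the remark before Lemma \ref{lem:gen} gives the same divisibility for every complex $\bu$ with $\Delta(\bu)\neq0$. Taking $t=1$, we find that $R$ vanishes at every zero $(\bu,\bmm)$ of $C$ with $\Delta(\bu)\neq0$. These zeros form a non-empty open subset of the hypersurface $C=0$, which is irreducible because $C$ is non-singular. Hence $C$ divides $R$.

By Lemma \ref{lem:dense}, the set $\Omega$ is Zariski dense in the hypersurface $C=0$. This proves Theorem \ref{thm:2}. \qed

\end{document}
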